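\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}

\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Prop}[subsection]{Proposition}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Exams}[subsection]{Examples}
\newtheorem{Claim}[subsubsection]{Claim}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\ord}{\mathrm{ord}}

\begin{document}

\begin{center}
{\bf Lagrangian fibrations on the coverings of nilpotent orbit closures}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}

\begin{abstract}
Let $\g$ be a complex semisimple Lie algebra. We prove that every fiber of the argument shift system of every regular element meets every adjoint orbit in a Lagrangian subvariety. As a consequence, each covering $X$ of a nilpotent orbit closure admits a flat Lagrangian fibration over an affine space. The fibration remains flat on the group theoretic {\bf Q}-factorial terminalizations of $X$, and it can be quantized. We also show that all Slodowy slices and all finite $W$-algebras carry polynomial completely integrable systems. The proofs do not depend on the type of $\g$.
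\end{abstract}

\begin{center}
{\bf Introduction}
\end{center}

Fix a complex semisimple Lie algebra $\g$ of rank $r$ and a nilpotent orbit $O \subset \g$ of dimension $2n$. A connected finite etale covering $X^0$ of $O$ has an affinization $X = \mathrm{Spec}\,\Gamma(X^0,\mathcal{O}_{X^0})$, which is finite over $\bar O$. It is a conical symplectic variety. Its birational geometry is well understood. Namikawa \cite{Na} wrote down a {\bf Q}-factorial terminalization
$$Y = G \times^Q(\mathfrak{n} + X') \to X$$
for the universal coverings in the classical types. By Losev \cite{Lo 1} and Matvieievskyi \cite{Ma}, a terminalization of this shape exists for all $X$.

For a projective symplectic variety, birational contractions are one of two basic kinds of morphisms. The other kind consists of the Lagrangian fibrations, whose fibers are all of the same dimension \cite{Mat}. The aim of this article is to supply the second kind for $X$ and $Y$. Since $X$ is affine, we do not ask for properness. By a {\em Lagrangian fibration} on a symplectic variety of dimension $2n$ we mean a flat surjective morphism $(H_1,\dots,H_n)$ to $\C^n$ such that the $H_i$ Poisson commute and each irreducible component of each fiber meets the smooth locus in a Lagrangian subvariety.

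There is a classical candidate. Let $p_1,\dots,p_r$ be the basic invariants of $\g$ and let $a \in \g$ be regular. The coefficients of the polynomials $p_i(x+ta)$ in $t$ Poisson commute \cite{M-F}. They define a map $\Phi_a : \g \to \C^N$, where $N = (\dim \g + r)/2$. On the regular orbits this system is complete for all regular $a$ (\cite{CRR}, \cite{P-Y}), and Moreau \cite{Mo} proved that $\Phi_a$ is flat on $\g$. Less has been known on the other orbits. Bolsinov \cite{Bo} showed that the system is complete on the orbit of $x$ for a suitable $a$ if and only if the centralizer $\g^x$ has index $r$. This equality is Elashvili's conjecture. It was verified by Yakimova \cite{Ya} in the classical types and by de Graaf \cite{dG}, with a computer, in the exceptional types. A later proof by Charbonnel and Moreau \cite{C-M} needs a computer for a few rigid orbits. These results concern a general $a$ and a general fiber. Flatness is a question about the most degenerate fiber.

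We prove the following.
\vspace{0.2cm}

(1) For every regular $a$ and every adjoint orbit $O$, all nonempty fibers of $\Phi_a\vert_O$ are Lagrangian (Theorem \ref{main}).

(2) Every covering $X$ has a Lagrangian fibration given by homogeneous functions. Its composite with $Y \to X$ is again a Lagrangian fibration (Theorem \ref{cover}).

(3) Every filtered quantization of $X$ is a free module over a commutative polynomial subalgebra in $n$ variables which quantizes this fibration (Corollary \ref{quant}).

(4) Every irreducible component of the intersection of a Slodowy slice with a nilpotent orbit closure has a completely integrable system of homogeneous polynomials. Every finite $W$-algebra has a quantum completely integrable system (Theorem \ref{slice}).
\vspace{0.2cm}

By Bolsinov's criterion, (1) contains Elashvili's conjecture, and our proof of it uses no classification. In connection with (3), quantum integrable systems on minimal orbits are studied in the recent preprint \cite{QIS}. The problem in (4) was considered by Dinar \cite{Di}, who solved it for certain nilpotent elements.

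The idea of the proof of (1) is as follows. Let $Z \subset O$ lie in a fiber of $\Phi_a$. For each $t \in \C$, a dense open part of the translate $Z + ta$ lies in a single orbit. Its Kirillov-Kostant form gives a 2-form $\Omega_t$ on that part of $Z$. The dimension of the orbit jumps with $t$, but the Grothendieck-Springer simultaneous resolution shows that $\Omega_t$ depends regularly on $t$. As $t \to \infty$, the regularity of $a$ forces $\Omega_t \to 0$. Hence $\Omega_t = 0$ for all $t$, and in particular for $t = 0$.

The argument shift system is known to be a Hitchin-type system on $\mathbf{P}^1$ with an irregular singular point (cf. \cite{FFT}). Our use of a Borel reduction along a curve is modelled on Ginzburg's proof that the global nilpotent cone is Lagrangian \cite{Gi}; see also \cite{BKV}. For (4) we combine (1) with a passage to initial forms, a device used for symmetric invariants in \cite{PPY}.

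Two questions are left open. We do not know whether an arbitrary conical symplectic variety has a Lagrangian fibration. Moreover, on Slodowy slices we obtain homogeneous systems that are also flat only under an additional hypothesis (Proposition \ref{cyclic}).

\setcounter{section}{-1}
\section{Preliminaries}

Throughout, $G$ is the simply connected group with Lie algebra $\g$. We identify $\g$ with $\g^*$ by the Killing form $\langle\ ,\ \rangle$. The Kirillov-Kostant form $\omega_{KK}$ has, at $x \in \g$, the value
$$\omega_x([\xi,x],[\eta,x]) = \langle x,[\xi,\eta]\rangle .$$
A subvariety of a symplectic manifold is {\em isotropic} if the form vanishes on its smooth locus. It is {\em Lagrangian} if, in addition, all its components have half the dimension. A subvariety of an isotropic subvariety is isotropic (\cite{C-G}, Proposition 1.3.30).
\vspace{0.2cm}

(P.1) {\bf The adjoint quotient and its simultaneous resolution}

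Let $p_1,\dots,p_r$ be homogeneous generators of $\C[\g]^G$, of degrees $d_1,\dots,d_r$. Put $\chi = (p_1,\dots,p_r) : \g \to \mathfrak{c} := \C^r$. Each fiber of $\chi$ consists of finitely many orbits, all of dimension $\le \dim\g - r$ \cite{Ko}. The elements whose orbit has dimension $\dim \g - r$ are called {\em regular}. They form an open set $\g_{reg}$. Over $\g_{reg}$ the spaces $[\g,x]$ form a vector bundle, and $\omega_x$ is a regular 2-form on this bundle.

Fix a Borel subgroup $B$ with Lie algebra $\mathfrak{b} = \mathfrak{t} \oplus \mathfrak{u}$, and put $\tilde\g = G \times^B \mathfrak{b}$. The maps $[g,y] \mapsto Ad_g(y)$ and $[g,y] \mapsto y \bmod \mathfrak{u}$ fit into a commutative diagram
$$
\begin{CD}
\tilde\g @>>> \g \\
@VVV @VV{\chi}V \\
\mathfrak{t} @>>> \mathfrak{c}.
\end{CD}
$$
We use two standard facts.

(a) The map $\tilde\g \to \g \times_{\mathfrak c} \mathfrak{t}$ is projective, and it is an isomorphism over $\g_{reg} \times_{\mathfrak c} \mathfrak{t}$ (cf. \cite{Sl}, \S 4).

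(b) For any adjoint orbit $O$ and any $\lambda \in \mathfrak{t}$, the intersection $O \cap (\lambda + \mathfrak{u})$ is isotropic in $O$ (\cite{C-G}, Theorem 3.3.7).
\vspace{0.2cm}

(P.2) {\bf The argument shift}

For $a \in \g$ write
$$p_i(x+ta) = \sum_{j=0}^{d_i-1} p_{i,j}(x)\,t^j + p_i(a)\,t^{d_i}.$$
There are $\sum d_i = N$ functions $p_{i,j}$, and they are homogeneous of positive degree. They are the components of $\Phi_a : \g \to \C^N$. Thus $\Phi_a(x) = \Phi_a(x')$ if and only if $\chi(x+ta) = \chi(x'+ta)$ for all $t$. The subalgebra $F_a \subset \C[\g]$ which they generate is Poisson commutative \cite{M-F}.

When $a$ is regular, there is a commutative subalgebra $\mathcal{F}_a \subset U(\g)$ with $\mathrm{gr}\,\mathcal{F}_a = F_a$. This is due to Rybnikov \cite{Ry} for semisimple $a$, and to Feigin, Frenkel and Toledano Laredo \cite{FFT} in general.

On a symplectic manifold of dimension $2n$, the Hamiltonian vector fields of commuting functions span isotropic subspaces. Therefore a Poisson commutative algebra of functions has transcendence degree at most $n$.
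\vspace{0.2cm}

(P.3) {\bf Coverings and their partial resolutions}

Let $\pi : X \to \bar O$ be as in the Introduction. We grade $\C[X]$ so that the linear functions on $\g$ have degree $2$ (cf. \cite{B-K}). Since $X$ is a symplectic variety (\cite{Na}, (P.3)), it has rational singularities. In particular it is Cohen-Macaulay.

Let $Q \subset G$ be a parabolic subgroup with Levi decomposition $\mathfrak{q} = \mathfrak{l} \oplus \mathfrak{n}$. Let $X'$ be the affinization of an $L$-equivariant covering $(X')^0$ of a nilpotent orbit $O' \subset \mathfrak{l}$. Put $Y = G \times^Q(\mathfrak{n} + X')$. If the Stein factorization of the natural map $Y \to \g$ is $X$, then we call $f : Y \to X$ an {\em induced partial resolution}. It is projective, birational and crepant. The symplectic form of $X$ extends to a symplectic form on $Y^0 := G \times^Q(\mathfrak{n} + (X')^0)$. Every $X$ has a {\bf Q}-factorial terminalization of this kind (\cite{Na}; \cite{Ma}, Corollary 4.3).

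We need an inequality of Lusztig (\cite{Lu}, Proposition 1.2). Let $O'_1 \subset \mathfrak{l}$ and $O_1 \subset \g$ be nilpotent orbits, and put $Y_1 = G \times^Q(\mathfrak{n} + O'_1)$. Then the fibers of $Y_1 \to \g$ over the points of $O_1$ have dimension at most
\begin{equation}\label{lusztig}
\tfrac12(\dim Y_1 - \dim O_1).
\end{equation}

\section{Adjoint orbits}

In this section an orbit need not be nilpotent. We begin with a formula for the Kirillov-Kostant form in which the orbit itself does not appear.

\begin{Lem}\label{formula}
Let $Z$ be a smooth irreducible variety and let $\lambda \in \mathfrak{t}$. Let $g : Z \to G$ and $y : Z \to \lambda + \mathfrak{u}$ be morphisms. Assume that $x := Ad_g(y)$ takes its values in one orbit $O$. For tangent vectors $v_1, v_2$ at a point of $Z$, put $\xi_i = g^{-1}dg(v_i) \in \g$. Then
\begin{equation}\label{star}
(x^*\omega_{KK})(v_1,v_2) = \langle y,[\xi_1,\xi_2]\rangle + \langle \xi_1, dy(v_2)\rangle - \langle \xi_2, dy(v_1)\rangle .
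\end{equation}
\end{Lem}

{\em Proof}. The map $y$ also takes its values in $O$. So $dy(v_i) = [\zeta_i,y]$ for some $\zeta_i \in \g$, and $dx(v_i) = Ad_g[\xi_i + \zeta_i, y]$. The left hand side of (\ref{star}) is therefore
$$\langle y,[\xi_1+\zeta_1,\xi_2+\zeta_2]\rangle .$$
By the invariance of the Killing form,
$$\langle y,[\xi_1,\zeta_2]\rangle = \langle \xi_1, dy(v_2)\rangle, \qquad \langle y,[\zeta_1,\xi_2]\rangle = -\langle \xi_2, dy(v_1)\rangle .$$
The remaining term $\langle y,[\zeta_1,\zeta_2]\rangle$ equals $(y^*\omega_{KK})(v_1,v_2)$. The closure of $y(Z)$ in $O$ is contained in $O \cap (\lambda + \mathfrak{u})$, so it is isotropic by (P.1), (b). Hence $y^*\omega_{KK}$ vanishes on a dense open subset of $Z$, and so on all of $Z$. $\square$
\vspace{0.2cm}

Now let $Z$ be a smooth irreducible variety and let $C$ be a smooth irreducible curve. Suppose that we are given morphisms
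$$A : Z \times C \to \g, \qquad \lambda : C \to \mathfrak{t}$$
such that

(i) $\chi(A(z,c)) = \chi(\lambda(c))$ for all $(z,c)$, and

(ii) $A(z,c)$ is regular for general $(z,c)$.

\noindent For $c \in C$ put $A_c = A(\cdot,c)$. By (i) the image of $A_c$ meets only finitely many orbits. Hence there is a unique orbit $O_c$ such that $Z_c := A_c^{-1}(O_c)$ is open and dense in $Z$. We have $A_c(Z) \subset \bar O_c$. In particular, $z \in Z_c$ whenever $A(z,c)$ is regular. Let $\Omega_c$ be the pull-back to $Z_c$ of the Kirillov-Kostant form of $O_c$.

\begin{Prop}\label{family}
There is a section $\Omega$ of the vector bundle $pr_Z^*\Omega^2_Z$ on $Z \times C$ whose restriction to $Z_c \times \{c\}$ is $\Omega_c$ for every $c \in C$.
\end{Prop}

{\em Proof}. By (i) we have a morphism $(A,\lambda) : Z \times C \to \g \times_{\mathfrak c} \mathfrak{t}$. By (ii) and (P.1), (a) it lifts to a rational map $\psi : Z \times C \dashrightarrow \tilde\g$. The map $\tilde\g \to \g \times_{\mathfrak c} \mathfrak{t}$ is proper and $Z \times C$ is normal. So $\psi$ is defined on an open set $U$ whose complement has codimension $\ge 2$. Notice that $U$ meets every divisor $Z \times \{c\}$.

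The bundle $G \to G/B$ is Zariski locally trivial. Hence $U$ is covered by open sets $U_\alpha$ on which $\psi = [g_\alpha, y_\alpha]$, with morphisms $g_\alpha : U_\alpha \to G$ and $y_\alpha : U_\alpha \to \mathfrak{b}$. They satisfy
$$A = Ad_{g_\alpha}(y_\alpha), \qquad y_\alpha(z,c) \in \lambda(c) + \mathfrak{u}.$$
Evaluate the right hand side of (\ref{star}) for $g_\alpha$, $y_\alpha$ on vectors tangent to $Z$. This defines a regular section $\Omega_\alpha$ of $pr_Z^*\Omega^2_Z$ on $U_\alpha$. By Lemma \ref{formula}, $\Omega_\alpha$ coincides with $\Omega_c$ on $U_\alpha \cap (Z_c \times \{c\})$ for each $c$. Since $Z_c$ is dense in $Z$, the $\Omega_\alpha$ agree on overlaps. They give a section on $U$, which extends to a section $\Omega$ on the smooth variety $Z \times C$.

For each $c$, the forms $\Omega\vert_{Z_c \times \{c\}}$ and $\Omega_c$ agree on a nonempty open set. Thus they are equal. $\square$

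\begin{Prop}\label{liouville}
Let $a \in \g$. Let $Z$ be a smooth irreducible locally closed subvariety of an orbit $O$ such that $\Phi_a$ is constant on $Z$. Assume, for all $z \in Z$, that $z + ta$ is regular when $\vert t\vert$ is large, and that
$$\lim_{t \to \infty}\omega_{z+ta}(v_1,v_2) = 0 \qquad \mathrm{for\ all}\ v_1,v_2 \in T_zZ \subset \g.$$
Then $Z$ is isotropic in $O$.
\end{Prop}

The proof shows that the $v_i$ are tangent to the orbit of $z+ta$ when this element is regular. So the limit makes sense.

{\em Proof}. The morphism $\C \to \mathfrak{c}$, $t \mapsto \chi(z+ta)$, does not depend on $z \in Z$. Let $C$ be the normalization of an irreducible component of $\C \times_{\mathfrak c} \mathfrak{t}$ which dominates $\C$. It comes with a finite surjective map $t : C \to \C$ and a map $\lambda : C \to \mathfrak{t}$. Then
$$A(z,c) := z + t(c)a$$
satisfies (i) and (ii). Let $\Omega$ be the section given by Proposition \ref{family}.

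Fix $z \in Z$ and $v_1,v_2 \in T_zZ$. Then
$$\varphi(c) := \Omega_{(z,c)}(v_1,v_2)$$
is a regular function on $C$. If $\vert t(c)\vert$ is large, then $A(z,c)$ is regular, so $z \in Z_c$. The differential of $A_c$ sends $v_i$ to $v_i$. Hence the $v_i$ are tangent to $O_c$ and
$$\varphi(c) = \omega_{z+t(c)a}(v_1,v_2).$$
As $t : C \to \C$ is finite, the assumption says that $\varphi$ tends to $0$ at each point at infinity of $C$. Therefore $\varphi = 0$.

Choose $c_0 \in C$ with $t(c_0) = 0$. Then $O_{c_0} = O$ and $Z_{c_0} = Z$. We conclude that $\omega_z(v_1,v_2) = \varphi(c_0) = 0$. $\square$

\begin{Thm}\label{main}
Let $a \in \g$ be regular and let $O$ be any adjoint orbit, of dimension $2n$. Then every nonempty fiber of $\Phi_a\vert_O$ is Lagrangian. In particular, the image of $F_a$ in $\C[O]$ has transcendence degree $n$.
\end{Thm}

{\em Proof}. Let $Z$ be the smooth locus of an irreducible component of a fiber, with its reduced structure. For $z \in Z$ we have $z + ta = t(a + t^{-1}z)$, which is regular for large $\vert t\vert$. By the definition of the Kirillov-Kostant form,
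$$\omega_{z+ta}(v_1,v_2) = t^{-1}\,\omega_{a+t^{-1}z}(v_1,v_2).$$
Fix a norm on $\g$. By (P.1) there is a constant $K$ such that $\vert\omega_x(v_1,v_2)\vert \le K\Vert v_1\Vert\,\Vert v_2\Vert$ for all $x$ near $a$ and all $v_1,v_2 \in [\g,x]$. Thus $\omega_{z+ta}(v_1,v_2) \to 0$, and $Z$ is isotropic by Proposition \ref{liouville}. In particular $\dim Z \le n$.

On the other hand, $\Phi_a(O)$ has dimension at most $n$ by (P.2). So every component of every fiber has dimension at least $n$. Both assertions follow. $\square$

\begin{Cor}\label{dims}
Let $a$ be regular. The fibers of $\Phi_a$ on $\bar O$ have dimension at most $\frac12\dim O$. The fibers of $\Phi_a$ on $\g$ have dimension at most $\frac12(\dim\g - r)$.
\end{Cor}

{\em Proof}. A fiber of $\Phi_a$ is contained in a fiber of $\chi$. So it meets only finitely many orbits, and Theorem \ref{main} applies to each of them. $\square$
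\vspace{0.2cm}

The second statement is Moreau's theorem \cite{Mo}.

\section{Coverings and their {\bf Q}-factorial terminalizations}

Let $O$ be a nilpotent orbit of dimension $2n$, and let $\pi : X \to \bar O$ be the finite map determined by an arbitrary connected covering $X^0 \to O$.
\vspace{0.2cm}

{\bf Construction of a Lagrangian fibration}: Take any regular $a \in \g$. Let $D$ be the image of $F_a$ in $\C[X]$. It is a finitely generated, positively graded domain. By Theorem \ref{main} it has dimension $n$. Choose a homogeneous system of parameters $H_1,\dots,H_n$ of $D$, and put
$$H = (H_1,\dots,H_n) : X \to \C^n .$$
Since $D$ is finite over $\C[H_1,\dots,H_n]$, each fiber of $H$ is a finite union of fibers of $\Phi_a \circ \pi$.
\vspace{0.2cm}

To treat partial resolutions we need the following familiar fact.

\begin{Lem}\label{limit}
Let $M$ be a smooth symplectic variety of dimension $2n$. Let $h : M \to \C^n$ be a flat morphism whose components Poisson commute. Then all nonempty fibers of $h$ are Lagrangian.
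\end{Lem}

{\em Proof}. All fibers have pure dimension $n$. Over a dense open set $U \subset \C^n$ the map $h$ is smooth. There the tangent spaces of the fibers are spanned by the Hamiltonian vector fields of the components of $h$, so they are isotropic.

Let $F$ be a component of an arbitrary fiber $h^{-1}(b)$. Take a line $T$ through $b$ which meets $U$. By flatness, $F$ lies in a component $M'$ of $h^{-1}(T)$ which dominates $T$. After a finite base change $T' \to T$ and a normalization, we get a family $M'' \to T'$ whose fibers over $b$ are generically reduced. Some component $F'$ of these fibers dominates $F$, and $M'' \to T'$ is smooth at the generic point of $F'$. The symplectic form pulls back to a relative 2-form on the smooth locus of $M'' \to T'$. This form vanishes on the general fibers, hence also on $F'$. Thus $F$ is isotropic. $\square$

\begin{Thm}\label{cover}
(1) The map $H : X \to \C^n$ is a Lagrangian fibration, and $\C[X]$ is a graded free module over $\C[H_1,\dots,H_n]$.

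(2) For every induced partial resolution $f : Y \to X$, the map $H \circ f$ is a Lagrangian fibration. In particular, $X$ has a {\bf Q}-factorial terminalization with a Lagrangian fibration.
\end{Thm}

{\em Proof}. (1) By Corollary \ref{dims} and the finiteness of $\pi$, the fibers of $H$ have dimension at most $n$. Hence they have pure dimension $n$. Since $X$ is Cohen-Macaulay and $\C^n$ is smooth, $H$ is flat. Its image is open, is stable under the contracting $\C^*$-action and contains $0$. So $H$ is surjective. A flat graded module which is bounded below is free.

The part of a fiber lying over $\bar O - O$ has dimension at most $n-1$, by Theorem \ref{main} for the boundary orbits. Therefore each component of the fiber meets $X^0$. It is isotropic there by Theorem \ref{main} for $O$.

(2) Let $F$ be a fiber of $H \circ f$. Take orbits $O'_1 \subset \bar O'$ and $O_1 \subset \bar O$, and define $Y_1$ as in (P.3). The map $Y \to G \times^Q(\mathfrak{n} + \bar O')$ is finite. Consider the part of $F$ which lies both over $Y_1$ and over $O_1$. Its image in $O_1$ has dimension at most $\frac12\dim O_1$ by Theorem \ref{main}. By (\ref{lusztig}) this part has dimension at most
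$$\tfrac12\dim O_1 + \tfrac12(\dim Y_1 - \dim O_1) = \tfrac12\dim Y_1 .$$
The right hand side equals $n$ for $O'_1 = O'$, and it is smaller otherwise. Hence $F$ has pure dimension $n$, and each of its components meets $Y^0$.

Locally $Y$ is a product of $X'$ and a smooth variety, so it is Cohen-Macaulay. Thus $H \circ f$ is flat. It is surjective by (1). Finally, apply Lemma \ref{limit} to $Y^0$. $\square$
\vspace{0.2cm}

The general fiber of $H$ may be reducible. One can remedy this by a finite extension of the base, and the result no longer depends on the choice of the $H_i$.

\begin{Prop}\label{base}
Let $\bar D$ be the integral closure of $D$ in $\C[X]$, and put $B_X = \mathrm{Spec}\,\bar D$.

(1) $B_X$ is finite over $\C^n$. The map $X \to B_X$ is surjective and equidimensional, and its general fiber is irreducible.

(2) $\bar D$ is a maximal Poisson commutative subalgebra of $\C[X]$.

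(3) $B_X$ has rational singularities.
\end{Prop}

{\em Proof}. (1) Let $K$ be the algebraic closure of $\mathrm{Frac}(D)$ in $\C(X)$. It is a finite extension of $\mathrm{Frac}(D)$. Since $X$ is normal, $\bar D$ is the integral closure of $D$ in $K$. So $\bar D$ is normal, graded and finite over $D$, and its fraction field is $K$. As $K$ is algebraically closed in $\C(X)$, the general fiber is irreducible.

The fibers of $X \to B_X$ lie in fibers of $H$, so they have pure dimension $n$. An equidimensional dominant map to a normal variety is open. The image contains the vertex and is $\C^*$-stable. Hence it is all of $B_X$.

(2) A derivation which kills $D$ also kills $K$. Applying this twice, we see that $\bar D$ is Poisson commutative. Suppose that $u \in \C[X]$ commutes with $\bar D$. By (P.2), $u \in K$. By (1) each prime divisor of $B_X$ is dominated by a prime divisor of $X$. So $u$ has no poles on $B_X$, and $u \in \bar D$.

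(3) Complete $H_1,\dots,H_n$ to a homogeneous system of parameters $H_1,\dots,H_{2n}$ of $\C[X]$. Let $T$ be an irreducible component of $\{H_{n+1} = \dots = H_{2n} = 0\}$. Then $T$ is finite and surjective over $B_X$. Restriction to $T$, followed by the normalized trace, is a $\bar D$-linear retraction $\C[X] \to \bar D$. By Boutot's theorem \cite{Bou}, a direct summand of a ring with rational singularities has rational singularities. $\square$
\vspace{0.2cm}

Let $\mathcal{A}$ be a filtered quantization of $\C[X]$. It has a quantum comoment map $U(\g) \to \mathcal{A}$, whose associated graded map is $\pi^*$ (cf. \cite{Lo 1}).

\begin{Cor}\label{quant}
(1) There are commuting elements $\hat H_1,\dots,\hat H_n \in \mathcal{A}$ with symbols $H_1,\dots,H_n$. They generate a polynomial ring, over which $\mathcal{A}$ is free both as a left and as a right module.

(2) Let $M$ be any simple $U(\g)$-module which contains a common eigenvector of $\mathcal{F}_a$. Then
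$$\mathrm{GKdim}\,M = \tfrac12\,\mathrm{GKdim}\bigl(U(\g)/\mathrm{Ann}\,M\bigr).$$
\end{Cor}

{\em Proof}. (1) Lift $H_i$ to a homogeneous element of $F_a$, then to $\mathcal{F}_a$, and map it to $\mathcal{A}$. The resulting elements commute. They are algebraically independent because their symbols are. By induction on the filtration, any lift of a homogeneous basis of $\C[X]$ over $\C[H_1,\dots,H_n]$ is a basis of $\mathcal{A}$ on either side.

(2) By \cite{Jo} the associated variety of $\mathrm{Ann}\,M$ is the closure of a nilpotent orbit $O_1$. Give $M$ the good filtration generated by the eigenvector. Then $\mathrm{gr}\,M$ is killed by all $p_{i,j}$. So its support lies in $\Phi_a^{-1}(0) \cap \bar O_1$, which has dimension at most $\frac12\dim O_1$ by Corollary \ref{dims}. The opposite inequality holds for every finitely generated module by Gabber's theorem (\cite{K-L}, Chapter 9). $\square$

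\begin{Exams}\end{Exams}
(1) Let $O$ be the minimal orbit of $sp(2n)$ and let $X = \C^{2n}$ be its double covering. An element $x \in O$ has rank one. So the characteristic polynomial of $x+ta$ depends affinely on $x$. For a regular diagonal $a$, the algebra $D$ is generated by $x_1y_1,\dots,x_ny_n$ in Darboux coordinates. We recover the moment map of the maximal torus.

(2) Let $X$ correspond to the universal covering of $O_{[8,5^2,4,3^2]} \subset sp(28)$, an orbit of dimension $336$. By \cite{Na}, Examples 2.5, the variety
$$Y = Sp(28) \times^{Q_{1,6,14,6,1}}(\mathfrak{n} + X_{[4,3^2,2,1^2]})$$
is a {\bf Q}-factorial terminalization of $X$. Each regular element of $sp(28)$ gives a Lagrangian fibration $Y \to \C^{168}$.

\section{Slodowy slices}

Let $(e,h,f)$ be an $sl(2)$-triple, let $O_e$ be the orbit of $e$, and put $\dim O_e = 2k$. Denote by $\g(j)$ the $j$-eigenspace of $ad\,h$. The Slodowy slice is $S = e + \g^f$. We recall some facts from \cite{G-G}.

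The action
$$\rho(s) = s^2Ad_{s^{-h}}$$
of $\C^*$ fixes $e$ and has weights $\ge 2$ on $\g^f$. It satisfies $\rho(s)^*\omega_{KK} = s^2\omega_{KK}$. The slice $S$ is transverse to all orbits, and $\C[S]$ is a positively graded Poisson algebra with a bracket of degree $-2$. Its symplectic leaves are the components of the intersections $S \cap O$, with the restriction of $\omega_{KK}$. If $O$ is nilpotent and $e \in \bar O$, then $S \cap \bar O$ is $\rho$-stable of pure dimension $\dim O - 2k$. In this case $\pi^{-1}(S)$ is the union of the transverse slices of $X$ at the points over $e$.

The Poisson variety $S$ is a Hamiltonian reduction of $\g$ by a unipotent group whose Lie algebra lies in $\oplus_{j<0}\,\g(j)$. The corresponding quantum reduction of $U(\g)$ is the finite $W$-algebra $\mathcal{W}$. It is filtered, with $\mathrm{gr}\,\mathcal{W} = \C[S]$.

For some $e$ the method of \S 1 applies directly. Let $d$ be the largest eigenvalue of $ad\,h$.

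\begin{Prop}\label{cyclic}
Assume that $e + a$ is regular for some $a \in \g(-d)$. Then, for every nilpotent orbit $O$ with $e \in \bar O$ and every covering $\pi : X \to \bar O$, the slice $\pi^{-1}(S)$ has a Lagrangian fibration given by homogeneous elements of $\C[S]$.
\end{Prop}

{\em Proof}. The element $a$ commutes with $\oplus_{j<0}\,\g(j)$. So the $p_{i,j}$ are invariant under the group used in the reduction, and their restrictions to $S$ Poisson commute. Since $\rho(s)a = s^{d+2}a$, these restrictions are homogeneous.

Let $Z$ be a smooth irreducible subvariety of $S$ contained in one orbit and in one fiber of $\Phi_a$. Put $t = s^{d+2}$. For $z \in Z$ we have
$$x_s := \rho(s)^{-1}(z+ta) = e + a + \rho(s)^{-1}(z-e).$$
As $s \to \infty$, this tends to the regular element $e+a$. For $v_1,v_2 \in T_zZ \subset \g^f$ we have $\Vert\rho(s)^{-1}v_i\Vert \le \mathrm{const}\cdot\vert s\vert^{-2}$. Therefore
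$$\omega_{z+ta}(v_1,v_2) = s^2\,\omega_{x_s}\bigl(\rho(s)^{-1}v_1,\rho(s)^{-1}v_2\bigr) \longrightarrow 0 .$$
By Proposition \ref{liouville}, $Z$ is isotropic.

Put $2m = \dim(S \cap \bar O)$. We have shown that the fibers of $\Phi_a$ on $S \cap O$ are isotropic, and that those on $S \cap (\bar O - O)$ have dimension $< m$. Together with (P.2), this shows that the image of $F_a$ in $\C[S \cap \bar O]$ has dimension $m$. Take a homogeneous system of parameters of this image. By transversality, $\pi^{-1}(S)$ is Cohen-Macaulay. The proof of Theorem \ref{cover}, (1) now applies without change. $\square$
\vspace{0.2cm}

The hypothesis holds, for instance, for the orbits $G_2(a_1)$, $F_4(a_3)$ and $E_8(a_7)$ (see \cite{EKV}). The shift by such an element $a$ is the one used in \cite{Di}. For an arbitrary $e$ we prove the following.

\begin{Thm}\label{slice}
Let $e$ be any nilpotent element of $\g$.

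(1) Let $O$ be a nilpotent orbit with $e \in \bar O$. Let $\Sigma$ be an irreducible component of $S \cap \bar O$, of dimension $2m$. Then $\C[\Sigma]$ contains $m$ algebraically independent homogeneous functions which Poisson commute.

(2) The algebra $\mathcal{W}$ contains $(\dim\g^e + r)/2$ commuting elements whose symbols in $\C[S]$ are algebraically independent.
\end{Thm}

Both numbers are the largest possible ones, by (P.2) applied to the leaves. By pull-back, (1) gives completely integrable systems on the transverse slices of all coverings $X$.

We first construct the systems in the completion at $e$, and then pass to initial forms. For a positively graded algebra $R = \oplus R_j$ put $\hat R = \prod R_j$. For $0 \ne u \in \hat R$, the {\em initial form} of $u$ is its lowest nonzero component. The degree of that component is denoted by $\ord(u)$.

Let $\mathcal{W}_\hbar$ be the Rees algebra of $\mathcal{W}$, with $\deg\hbar = 1$. Let $\mathbf{A}_\hbar$ be the Weyl algebra over $\C[\hbar]$ with generators $x_1,\dots,x_k,y_1,\dots,y_k$ of degree $1$ and with $[y_i,x_j] = \delta_{ij}\hbar^2$. Put
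$$\mathcal{B} = \mathbf{A}_\hbar \otimes_{\C[\hbar]} \mathcal{W}_\hbar .$$
This is a positively graded algebra. The bracket $\hbar^{-2}[\ ,\ ]$ has degree $-2$, and $\mathcal{B}_1$ is spanned by the $x_i$, the $y_i$ and $\hbar$.

Let $U_\hbar$ be the algebra generated by $\g$ over $\C[\hbar]$ with the relations $\xi\eta - \eta\xi = \hbar^2[\xi,\eta]$. Losev's decomposition theorem (\cite{Lo 2}, \S 3.3) states that the completion of $U_\hbar$ at $e$ is isomorphic to $\hat{\mathcal{B}}$ as a topological $\C[[\hbar]]$-algebra. Modulo $\hbar$ this is the Poisson splitting of the formal neighborhood of $e$ in $\g$ as $\hat{\C}^{2k} \times \hat S$. The formal neighborhood of $e$ in $\bar O$ corresponds to the product of $\hat{\C}^{2k}$ with the completion of $S \cap \bar O$.

\begin{Prop}\label{formal}
Put $m_0 = N - k = (\dim\g^e + r)/2$. There are commuting elements $\hat F_1,\dots,\hat F_{m_0} \in \hat{\mathcal{W}}_\hbar$ without constant term whose reductions $F_j$ modulo $\hbar$ have the following properties.

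(1) $F_1,\dots,F_{m_0}$ form part of a system of parameters of $\widehat{\C[S]}$.

(2) For every $\Sigma$ as in Theorem \ref{slice}, the ring $\widehat{\C[\Sigma]}/(F_1,\dots,F_{m_0})$ has dimension at most $\frac12\dim\Sigma$.
\end{Prop}

{\em Proof}. Take a regular element $a$. By Theorem \ref{main}, the map $\Phi_a\vert_{O_e}$ has rank $k$ at a general point. Replacing $a$ by a conjugate, we may assume that it has rank $k$ at $e$.

By (P.2), the $N$ functions $p_{i,j} - p_{i,j}(e)$ lift to commuting elements $P_1,\dots,P_N$ of $U_\hbar$. We regard them as elements of $\hat{\mathcal{B}}$. After subtracting multiples of $\hbar$, their components of degree $1$ are linear forms in the $x_i, y_i$. These linear forms are the differentials along $O_e$. Number the $P_i$ so that the first $k$ linear forms are independent. They commute, so after a linear symplectic change of variables we have
$$P_i = y_i + (\mathrm{terms\ of\ degree} \ge 2), \qquad 1 \le i \le k .$$

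\begin{Claim}
There is an automorphism $\sigma$ of $\hat{\mathcal{B}}$ with $\sigma(P_i) = y_i$ for $1 \le i \le k$. It is a convergent product of automorphisms $\exp(\hbar^{-2}ad\,T)$ with $T$ homogeneous of degree $\ge 3$.
\end{Claim}

{\em Proof}. Write the elements of $\mathcal{B}$ with the variables $x_i$ on the left. Then $\hbar^{-2}ad\,y_i = \partial/\partial x_i$. Suppose that
$$P_i = y_i + R_i + (\mathrm{terms\ of\ degree} > l),$$
where $R_i \in \mathcal{B}_l$ and $l \ge 2$. Since $2l - 2 > l-1$, the component of degree $l-1$ of the equation $\hbar^{-2}[P_i,P_j] = 0$ is
$$\partial R_j/\partial x_i = \partial R_i/\partial x_j .$$
By the Poincar\'e lemma there is $T \in \mathcal{B}_{l+1}$ with $\partial T/\partial x_i = R_i$ for all $i \le k$. The derivation $\hbar^{-2}ad\,T$ raises degrees by $l - 1 \ge 1$, and it sends $y_i$ to $-R_i$. So its exponential sends $P_i$ to $y_i$ plus terms of degree $> l$. We repeat this for $l = 2,3,\dots$. $\square$
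\vspace{0.2cm}

The elements $\sigma(P_{k+1}),\dots,\sigma(P_N)$ commute with all $y_i$, so they do not involve the $x_i$. They lie in the subalgebra $\hat{\mathcal{W}}_\hbar[[y_1,\dots,y_k]]$, in which the $y_i$ are central. Put
$$\hat F_j := \sigma(P_{k+j})\vert_{y=0} \in \hat{\mathcal{W}}_\hbar .$$
These elements commute and have no constant term.

Modulo $\hbar$, the automorphism $\sigma$ is a convergent product of Hamiltonian flows. Thus it preserves every Poisson ideal, and in particular the ideal of $\bar O$. Let $E$ denote either $\g$ or $\bar O$. It follows that $\sigma$ identifies the completed local ring at $e$ of the fiber of $\Phi_a\vert_E$ with
$$\Bigl(\widehat{\C[S \cap E]}/(F_1,\dots,F_{m_0})\Bigr)[[x_1,\dots,x_k]] .$$
Now apply Corollary \ref{dims}. For $E = \g$, the ring in parentheses has dimension at most $\frac12(\dim\g - r) - k = \dim S - m_0$. This is (1). For $E = \bar O$, it has dimension at most $\frac12\dim O - k = \frac12\dim\Sigma$. This gives (2). $\square$
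\vspace{0.2cm}

The initial forms of the $F_j$ may be algebraically dependent. The next two lemmas show that no transcendence degree is lost if we use the initial forms of all polynomials in the $F_j$. In both lemmas $R$ is a finitely generated, positively graded commutative domain with $R_0 = \C$. Then $\hat R$ is a complete local domain, and $\ord(uv) = \ord(u) + \ord(v)$.

\begin{Lem}\label{order}
Let $F_1,\dots,F_m \in \hat R$ be part of a system of parameters. There is an integer $c \ge 1$ such that
$$\ord\,P(F_1,\dots,F_m) \le c\cdot\deg P$$
for every nonzero polynomial $P$.
\end{Lem}

{\em Proof}. Extend the $F_i$ to a system of parameters $F_1,\dots,F_q$. Then $\hat R$ is finite over the power series ring $\C[[F_1,\dots,F_q]]$. The derivations $\partial/\partial F_i$ extend to the fraction field of $\hat R$. By finiteness there is $0 \ne \Delta \in \hat R$ such that all $\delta_i := \Delta\cdot\partial/\partial F_i$ map $\hat R$ to itself.

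Let $w$ be the largest degree in a finite set of homogeneous generators of $R$. A derivation of $\hat R$ is continuous, so by the Leibniz rule it lowers $\ord$ by at most $w$. If $P$ is not constant, choose $i$ with $\partial_iP \ne 0$. Then
$$\ord\,P(F) \le w + \ord\,\delta_i(P(F)) = w + \ord\,\Delta + \ord\,(\partial_iP)(F).$$
By induction on $\deg P$ we may take $c = w + \ord\,\Delta$. $\square$

\begin{Lem}\label{growth}
Let $D \subset R$ be a graded subalgebra of transcendence degree $s$, not necessarily finitely generated. Then $\dim D_{\le l} \le \mathrm{const}\cdot l^s$ for all $l \ge 1$.
\end{Lem}

{\em Proof}. The fraction field of $D$ is finitely generated. So there is a finitely generated subalgebra $D' \subset D$ with the same fraction field. Choose an irreducible closed subvariety $T \subset \mathrm{Spec}\,R$ of dimension $s$ which dominates $\mathrm{Spec}\,D'$. Every nonzero element of $D$ has a nonzero multiple in $D'$. Hence the restriction $D \to \C[T]$ is injective. The image of $R_{\le l}$ in $\C[T]$ is spanned by monomials of length at most $l$ in a fixed finite set of generators. So its dimension is at most $\mathrm{const}\cdot l^s$. $\square$
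\vspace{0.2cm}

{\em Proof of Theorem \ref{slice}}. (1) Put $R = \C[\Sigma]$. By Proposition \ref{formal}, (2), the $F_j$ generate an ideal of height at least $m$ in $\hat R$. So $m$ general linear combinations $F'_1,\dots,F'_m$ of them form part of a system of parameters.

Let $D \subset R$ be the span of the initial forms of the elements of $\C[F'_1,\dots,F'_m]$. It is a graded subalgebra. It is Poisson commutative, because the $F'_j$ commute and the bracket is homogeneous.

The polynomials of degree at most $l$ in the $F'_j$ form a vector space of dimension $\binom{l+m}{m}$. The initial forms of its elements span a space of the same dimension. By Lemma \ref{order} this space lies in $D_{\le cl}$. By Lemma \ref{growth}, $D$ has transcendence degree at least $m$. It remains to choose $m$ algebraically independent homogeneous elements of $D$.

(2) Let $\mathcal{D}_\hbar \subset \mathcal{W}_\hbar$ be the span of the initial forms of the elements of $\C[\hbar,\hat F_1,\dots,\hat F_{m_0}]$. It is a commutative graded subalgebra. Let $c$ be the constant of Lemma \ref{order} for $R = \C[S]$ and $F_1,\dots,F_{m_0}$.

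Let $P$ be a nonzero polynomial of degree at most $l$ in $\hbar$ and $m_0$ further variables. Write $P = \hbar^jP'$ with $P'\vert_{\hbar=0} \ne 0$. Reduction modulo $\hbar$ cannot decrease $\ord$. Hence
$$\ord\,P(\hbar,\hat F) \le j + \ord\,P'(0,F) \le j + c(l-j) \le cl .$$
It follows that
$$\dim(\mathcal{D}_\hbar)_{\le cl} \ge \binom{l+m_0+1}{m_0+1}.$$
So for each $l$ there is a graded piece of $\mathcal{D}_\hbar$ of degree at most $cl$ and of dimension at least $\epsilon\,l^{m_0}$, where $\epsilon > 0$ does not depend on $l$.

Let $\mathcal{D} \subset \mathcal{W}$ be the image of $\mathcal{D}_\hbar$ under $\hbar \mapsto 1$. It is a commutative subalgebra. The specialization identifies $(\mathcal{W}_\hbar)_j$ with the $j$-th filtered piece of $\mathcal{W}$. Therefore the graded subalgebra $\mathrm{gr}\,\mathcal{D} \subset \C[S]$ satisfies
$$\dim(\mathrm{gr}\,\mathcal{D})_{\le cl} \ge \epsilon\,l^{m_0}.$$
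By Lemma \ref{growth} it contains $m_0$ algebraically independent homogeneous elements. Their lifts to $\mathcal{D}$ are the required commuting elements. $\square$

\begin{thebibliography}{CRR}

\bibitem[BKV]{BKV} Baraglia, D., Kamgarpour, M., Varma, R.: Complete integrability of the parahoric Hitchin system, Int. Math. Res. Not. (2019)

\bibitem[Bo]{Bo} Bolsinov, A.: Commutative families of functions related to consistent Poisson brackets, Acta Appl. Math. {\bf 24} (1991)

\bibitem[Bou]{Bou} Boutot, J.-F.: Singularit\'es rationnelles et quotients par les groupes r\'eductifs, Invent. Math. {\bf 88} (1987)

\bibitem[B-K]{B-K} Brylinski, R., Kostant, B.: Nilpotent orbits, normality, and Hamiltonian group actions, J. Amer. Math. Soc. {\bf 7} (1994)

\bibitem[C-M]{C-M} Charbonnel, J.-Y., Moreau, A.: The index of centralizers of elements of reductive Lie algebras, Doc. Math. {\bf 15} (2010)

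\bibitem[C-G]{C-G} Chriss, N., Ginzburg, V.: Representation theory and complex geometry, Birkh\"auser (1997)

\bibitem[CRR]{CRR} Crooks, P., Rosemann, S., R\"oser, M.: Slodowy slices and the complete integrability of Mishchenko-Fomenko subalgebras on regular adjoint orbits, preprint (2018)

\bibitem[dG]{dG} de Graaf, W.: Computing with nilpotent orbits in simple Lie algebras of exceptional type, LMS J. Comput. Math. {\bf 11} (2008)

\bibitem[Di]{Di} Dinar, Y.: On integrability of transverse Lie-Poisson structures at nilpotent elements, J. Geom. Phys. {\bf 155} (2020)

\bibitem[EKV]{EKV} Elashvili, A., Kac, V., Vinberg, E.: Cyclic elements in semisimple Lie algebras, Transform. Groups {\bf 18} (2013)

\bibitem[FFT]{FFT} Feigin, B., Frenkel, E., Toledano Laredo, V.: Gaudin models with irregular singularities, Adv. Math. {\bf 223} (2010)

\bibitem[G-G]{G-G} Gan, W. L., Ginzburg, V.: Quantization of Slodowy slices, Int. Math. Res. Not. (2002)

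\bibitem[Gi]{Gi} Ginzburg, V.: The global nilpotent variety is Lagrangian, Duke Math. J. {\bf 109} (2001)

\bibitem[Jo]{Jo} Joseph, A.: On the associated variety of a primitive ideal, J. Algebra {\bf 93} (1985)

\bibitem[Ko]{Ko} Kostant, B.: Lie group representations on polynomial rings, Amer. J. Math. {\bf 85} (1963)

\bibitem[K-L]{K-L} Krause, G., Lenagan, T.: Growth of algebras and Gelfand-Kirillov dimension, Graduate Studies in Math. {\bf 22}, Amer. Math. Soc. (2000)

\bibitem[Lo 1]{Lo 1} Losev, I.: Deformations of symplectic singularities and orbit method for semisimple Lie algebras, Selecta Math. {\bf 28} (2022)

\bibitem[Lo 2]{Lo 2} Losev, I.: Quantized symplectic actions and $W$-algebras, J. Amer. Math. Soc. {\bf 23} (2010)

\bibitem[Lu]{Lu} Lusztig, G.: Intersection cohomology complexes on a reductive group, Invent. Math. {\bf 75} (1984)

\bibitem[Mat]{Mat} Matsushita, D.: Equidimensionality of Lagrangian fibrations on holomorphic symplectic manifolds, Math. Res. Lett. {\bf 7} (2000)

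\bibitem[Ma]{Ma} Matvieievskyi, D.: On the affinization of a nilpotent orbit cover, preprint (2020)

\bibitem[M-F]{M-F} Mishchenko, A., Fomenko, A.: Euler equations on finite-dimensional Lie groups, Math. USSR Izv. {\bf 12} (1978)

\bibitem[Mo]{Mo} Moreau, A.: A remark on Mishchenko-Fomenko algebras and regular sequences, Selecta Math. {\bf 24} (2018)

\bibitem[Na]{Na} Namikawa, Y.: Birational geometry for the covering of a nilpotent orbit closure, Selecta Math. {\bf 28} (2022)

\bibitem[PPY]{PPY} Panyushev, D., Premet, A., Yakimova, O.: On symmetric invariants of centralisers in reductive Lie algebras, J. Algebra {\bf 313} (2007)

\bibitem[P-Y]{P-Y} Panyushev, D., Yakimova, O.: Poisson-commutative subalgebras and complete integrability on non-regular coadjoint orbits and flag varieties, Math. Z. {\bf 295} (2020)

\bibitem[QIS]{QIS} Quantum integrable systems on minimal nilpotent orbits, arXiv:2612.33481

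\bibitem[Ry]{Ry} Rybnikov, L.: The argument shift method and the Gaudin model, Funct. Anal. Appl. {\bf 40} (2006)

\bibitem[Sl]{Sl} Slodowy, P.: Simple singularities and simple algebraic groups, Lecture Notes in Math. {\bf 815}, Springer (1980)

\bibitem[Ya]{Ya} Yakimova, O.: The index of centralizers of elements in classical Lie algebras, Funct. Anal. Appl. {\bf 40} (2006)

\end{thebibliography}

\end{document}
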